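# The speed of the dilute frog model: a round limit shape and the Brunet–Derrida expansion to third order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the frog model on $\mathbb Z^d$, $d\ge2$, with density $r\to0$. We prove that the rescaled limit shape converges to a Euclidean ball of explicit radius, which answers a question of Fukushima and Kubota. We also determine the next two terms of the speed, uniformly in the direction. The second term is the Brunet–Derrida correction. The third is a $d$-dimensional form of the correction predicted in one dimension by Brunet, Derrida, Mueller and Munier, with their coefficient $3$ replaced by $3(d+1)/2$.

## 1. Introduction

Let $d\ge2$. Each site of $\mathbb Z^d$ is *occupied* independently with probability $r$, and we always condition on the origin being occupied. Each site $x$ carries an independent discrete-time simple random walk started at $x$. Let $\tau(x,y)$ be the first time this walk hits $y$.

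A *chain* from $x$ to $y$ is a sequence of distinct sites $x=x_0,\dots,x_n=y$ with $x_0,\dots,x_{n-1}$ occupied. The passage time $T(x,y)$ is the infimum of $\sum_i\tau(x_i,x_{i+1})$ over such chains. Thus $T(0,y)$ is the first time an active frog visits $y$.

Alves, Machado, Popov and Ravishankar [1] proved the shape theorem. There is a norm $\mu_r$, with unit ball $\mathcal B_r$, such that almost surely $T(0,nx)/n\to\mu_r(x)$ for $x\in\mathbb Z^d$, and for every $\varepsilon>0$ and all large $t$,
$$(1-\varepsilon)t\mathcal B_r\cap\mathbb Z^d\subset\{x:T(0,x)\le t\}\subset(1+\varepsilon)t\mathcal B_r .$$

### Previous results

Fukushima and Kubota [8] proved that, as $r\to0$, the ratio $\mu_r(x)/|x|$ is within constant factors of $\sqrt{\log(1/r)/r}$ for $d=2$, and of $r^{-1/2}$ for $d\ge3$. They asked whether the rescaled shape converges to a Euclidean ball, and suggested a connection with branching Brownian motion.

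Finer asymptotics have been studied for one-dimensional fronts with a large population parameter $N$.

- Brunet and Derrida [4] predicted a relative slowdown $\pi^2/(2\log^2N)$.
- Brunet, Derrida, Mueller and Munier [5] predicted the next term: $\log N$ should be replaced by $\log N+3\log\log N$.
- Bérard and Gouéré [2] proved the first prediction for branching random walk with selection.
- Mueller, Mytnik and Quastel [12] proved it for the noisy Fisher–KPP equation. Their error is $O(\log\log N/\log^3N)$, which is the size of the predicted next term.
- Maillard [11], building on [3], obtained the term $3\log\log N$ for branching Brownian motion with selection on the time scale $\log^3N$. As he points out, this does not determine the asymptotic speed.

The effect of higher dimensions was raised in the physics literature, for example in [14].

### The result

Let $\gamma_d$ be the probability that simple random walk never returns to its starting point. Put
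$$\lambda=\begin{cases}\pi r/\log(1/r),&d=2,\\ \gamma_d\, r,&d\ge3,\end{cases}\qquad N=r\lambda^{-d/2},\qquad L=\log N,\qquad W_*=L+\frac{3(d+1)}2\log L .$$
So $L=\log\log(1/r)+O(1)$ for $d=2$, and $L=(\frac d2-1)\log(1/r)+O(1)$ for $d\ge3$. Write $|\cdot|$ for the Euclidean norm.

**Theorem.** *For every $d\ge2$ there are $C<\infty$ and $r_0>0$ such that, for all $r<r_0$ and $x\in\mathbb R^d\setminus\{0\}$,*
$$\left|\sqrt{\frac{2\lambda}d}\;\frac{\mu_r(x)}{|x|}-1-\frac{\pi^2}{2W_*^2}\right|\le\frac C{L^3}.$$
*Equivalently, uniformly in the direction, the speed is*
$$\frac{|x|}{\mu_r(x)}=\sqrt{\frac{2\lambda}d}\left(1-\frac{\pi^2}{2L^2}+\frac{3(d+1)\pi^2}{2}\,\frac{\log L}{L^3}+O(L^{-3})\right).$$

In particular, in the Hausdorff metric,

- for $d=2$, the set $\sqrt{\log(1/r)/r}\,\mathcal B_r$ converges to the disc of radius $\sqrt\pi$;
- for $d\ge3$, the set $r^{-1/2}\mathcal B_r$ converges to the ball of radius $\sqrt{2\gamma_d/d}$.

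All three terms are new for the frog model. To my knowledge, the second term had not been proved for any locally interacting particle system in dimension $d\ge2$. Nor had the third been proved for the asymptotic speed of such a system in any dimension. The error $O(L^{-3})$ is the effect of multiplying $N$ by a constant. Setting $d=1$ in the formula gives exactly the prediction of [5].

### Method

Up to a constant, $e^{W_*}$ is the number of frogs in a box of size $L^3\times(L^{3/2})^{d-1}$ in natural units. We measure how far a chain is ahead of schedule, and call this its height. Both bounds show that the speed is that of chains whose height is confined to an interval of length $W_*+O(1)$.

For the upper bound on the speed we count chains. When the height drops by more than $W_*+O(1)$ within such a box, we forget that part of the chain and count only its endpoint. For the lower bound we use a weighted second moment, and iterate it by propagating measures of small energy.

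Several tools are borrowed. Confinement to a strip and the time scale $L^3$ come from [3, 5, 11]. The path decomposition in Section 3 is the decomposition at $h$-extrema of Neveu and Pitman [13]. Second moments over pairs of random paths go back to Kesten's argument in [6]. The final step is a standard comparison with oriented percolation [7, 10].

**Conventions.** Constants $c,C$ depend only on $d$. Each of the two bounds uses a large constant $A$, chosen last, on which $c$ and $C$ do not depend. We always take $r$ small in terms of $d$ and $A$. The notation $O(L^{-\infty})$ means $O(L^{-K})$ for every fixed $K$.

## 2. Rescaling and hitting estimates

Given $m\in[1,2]$, set
$$\sigma=m/\lambda,\qquad \ell=\sqrt{\sigma/(2d)},\qquad D=L^3 .$$
From now on time is measured in units of $\sigma$ and space in units of $\ell$. Sites are points of $\mathbb L=\ell^{-1}\mathbb Z^d$, and $\tau,T$ denote rescaled times. The rescaled time constant $\mu$ satisfies
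$$2\sqrt m\,\mu=\sqrt{2\lambda/d}\;\mu_r .\tag{2.1}$$
Also $\ell^{-1}=O(L^{-\infty})$, and
$$r\ell^dD^{(d+1)/2}\asymp e^{W_*}.\tag{2.2}$$
By (2.1), the Theorem follows from the next two propositions.

**Proposition A.** *For some $m=1+\pi^2/W_*^2+O(L^{-3})$, we have $\mu(x)\ge|x|/2$ for all $x$.*

**Proposition B.** *For some $m=1+\pi^2/W_*^2+O(L^{-3})$, we have $\mu(x)\le(\frac12+L^{-3})|x|$ for all $x$.*

Let $g_t(\xi)=(4\pi t)^{-d/2}e^{-|\xi|^2/4t}$. All Brownian motions below have variance $2t$ per coordinate. For $\xi\in\mathbb L\setminus\{0\}$ and $t\in\sigma^{-1}\mathbb N$, put
$$k(\xi,t)=r\,\mathbf P(\tau(0,\xi)=t).$$

**Lemma 1.** *Fix $K$. The following estimates hold uniformly.*

*(a) If $\xi\in\mathbb L$, $|\xi|\ge L^{-K}$ and $0\le t\le L^K$, then*
$$r\ell^d\,\mathbf P(\tau(0,\xi)\le t)=m\int_0^tg_s(\xi)\,ds+O(L^{-\infty}).$$

*(b) If $\theta\in\mathbb C^d$, $\beta\in\mathbb C$, $|\theta|,|\beta|\le L^K$ and $\operatorname{Re}\beta-|\operatorname{Re}\theta|^2\ge\frac1{10}$, then*
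$$\sum_{\xi,t}k(\xi,t)e^{\theta\cdot\xi-\beta t}=\frac m{\beta-\sum_i\theta_i^2}+O(L^{-\infty}).$$

*Proof.* Let $p_n(y)$ be the transition probabilities of the unscaled walk, and $G_n(y)=\sum_{j\le n}p_j(y)$. For $d=2$ we have $G_n(0)=\pi^{-1}\log n+O(1)$. For $d\ge3$ we have $G_n(0)=\gamma_d^{-1}+O(n^{-1/2})$. Hence, whenever $n/\sigma$ lies between two fixed powers of $L$,
$$G_n(0)=(r/\lambda)(1+O(L^{-\infty})).\tag{2.3}$$

(a) For $n$ of the correct parity, the local limit theorem [9, Theorem 1.2.1] gives
$$p_n(\ell\xi)=2\ell^{-d}g_{n/\sigma}(\xi)+O(n^{-1-d/2}).$$
Use this for $n\ge\sigma^{1-1/d}$. For smaller $n$, both $p_n(\ell\xi)$ and $g_{n/\sigma}(\xi)$ are smaller than any power of $1/\sigma$, the former by Hoeffding's inequality. Since $g_s(\xi)$ and $\partial_sg_s(\xi)$ are bounded by powers of $L$, summation gives
$$G_{\lfloor t\sigma\rfloor}(\ell\xi)=\sigma\ell^{-d}\Big(\int_0^tg_s(\xi)\,ds+O(L^{-\infty})\Big).$$
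Decomposing at the first visit to $y$,
$$\frac{G_n(y)}{G_{n+n'}(0)}\le \mathbf P(\text{the walk hits $y$ by step }n)\le\frac{G_{n+n'}(y)}{G_{n'}(0)} .$$
Take $n'=\lceil\sigma L^{-K'}\rceil$ with $K'$ arbitrarily large, and use (2.3) and $\lambda\sigma=m$.

(b) The same decomposition shows that the sum equals
$$r\left(\frac1{\widehat G\,\big(1-e^{-\beta/\sigma}d^{-1}\sum_i\cosh(\theta_i/\ell)\big)}-1\right),\qquad\widehat G=\sum_ne^{-\beta n/\sigma}p_n(0).$$
The series converge absolutely by the assumption on real parts. Split $\widehat G$ at the index $n'$ above. The lower part is $G_{n'}(0)(1+O(L^{K-K'}))$. The upper part is $O(\log L)$ if $d=2$, and $O(n'^{-1/2})$ if $d\ge3$. So $\widehat G=(r/\lambda)(1+O(L^{-\infty}))$, and Taylor expansion finishes the proof. ∎

Fix an orthonormal basis $u=u_1,u_2,\dots,u_d$. All estimates are uniform in this choice. The *gain* of a space-time step $(\xi,t)$ is
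$$\Delta=u\cdot\xi-2t .$$
Lemma 1(b) gives
$$\sum k\,e^{\alpha\Delta}\le C\qquad(\tfrac14\le\alpha\le\tfrac74).\tag{2.4}$$

## 3. Proof of Proposition A

In this section
$$h=W_*+A,\qquad m=1+\frac{\pi^2}{(h+15)^2}-\frac2D .$$
A *path* is a finite sequence of steps $(\xi,t)$. Its *height* process $V_i$ has the gains as increments. Its *weight* is the product of $k(\xi,t)e^{\Delta}$ over its steps.

We use the $2d-1$ linear functions
$$\psi(\xi,t)=t/D\qquad\text{and}\qquad\psi(\xi,t)=\pm u_j\cdot\xi/\sqrt D\quad(2\le j\le d).$$
The *$\psi$-weight* of a path is the product of $ke^{\Delta+\psi}$ over its steps.

**Lemma 2.** *Let $H\in\{h,h+1\}$, and let $\psi$ be one of these functions.*

*(i) For any initial height in $[0,H]$, the paths staying in $[0,H]$ have finite total $\psi$-weight.*

*(ii) Start at height $0$ or $H$, and consider the paths that end at their first exit from $[0,H]$. The sum of their $\psi$-weights, each multiplied by $\exp(-\frac14\operatorname{dist}(V_{\rm end},[0,H]))$, is at most $20/21$.*

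*Proof.* Let $P$ be the image of the measure $ke^{\Delta+\psi}$ under $\Delta$, and put $\varrho=\sqrt{1-1/D}$. By Lemma 1(b), for each choice of $\psi$ and for $|s|$ at most any fixed power of $L$,
$$\int e^{isv}P(dv)=\frac m{\varrho^2+s^2}+O(L^{-\infty}).$$
The main term is the Fourier transform of the density $\frac m{2\varrho}e^{-\varrho|v|}$. Lemma 1(b) with real parameters also gives $\int|v|\,P(dv)\le C$. By Esseen's smoothing inequality, the distribution functions of the two measures differ by $O(L^{-\infty})$. So do their integrals against any function whose supremum and total variation are $O(1)$.

Put $\omega=\pi/(H+14)$ and
$$\Phi(y)=\begin{cases}\sin(\omega(y+7)),&y\in[0,H],\\ \frac{21}{20}\sin(7\omega)\,e^{-\operatorname{dist}(y,[0,H])/4},&\text{otherwise.}\end{cases}$$
Convolution with $\frac m{2\varrho}e^{-\varrho|v|}$ multiplies the function $\sin(\omega(y+7))$ by $m/(\varrho^2+\omega^2)$. At a point $y\in[0,H]$, replacing this function by $\Phi$ changes the convolution by a positive multiple of
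$$\int_0^\infty e^{-\varrho x}\Big(\tfrac{21}{20}\sin(7\omega)e^{-x/4}-\sin(\omega(7-x))\Big)dx=\omega\,(5.88-6+o(1))<0 .$$
Now $m\le\varrho^2+\omega^2-1/D$, and $\Phi\ge c/L$ on $[0,H]$. Therefore
$$\int\Phi(y+v)\,P(dv)\le\Big(1-\frac1{2D}\Big)\Phi(y),\qquad y\in[0,H].$$
Iterating up to the exit time gives (i). It also gives (ii), because $\Phi(0)=\Phi(H)=\sin7\omega$. ∎

### Ascents and descents

A path is *flat* if its heights have oscillation at most $h$. Flat paths have finite total weight. Indeed, each stays in $[0,h+1]$ when started from a suitable integer height, so Lemma 2(i) applies with $\psi=t/D\ge0$.

A path with heights $V_0,\dots,V_n$ is an *ascent* if
$$V_0\le V_i<V_n\ \ (i<n),\qquad V_n-V_0>h,\qquad V_i-V_j\le h\ \ (i<j).$$
It is a *descent* if the numbers $-V_i$ satisfy these conditions. In both cases its *excess* is $\delta=|V_n-V_0|-h$.

Cut an ascent when it first exceeds $V_0+h$, and at every later strict record. Up to translation, each piece is a path as in Lemma 2(ii) with $H=h$. The overshoots of the pieces add up to $\delta$. Descents are cut in the same way. Hence, for either family,
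$$\sum(\psi\text{-weight})\,e^{-\delta/4}\le\sum_{j\ge1}(20/21)^j=20 .\tag{3.1}$$

Every path consists of a flat piece, then alternating ascents and descents, then a flat piece. Any of these parts may be empty. To see this, consider the first time the oscillation exceeds $h$, and suppose that this happens by an upward step. Cut at a time when the minimum so far is attained. From there, continue until the height is more than $h$ below its running maximum, or until the path ends. Cut at the first time this maximum was attained. The piece between the two cuts is an ascent. If the path ended without such a drop, the remainder is flat. Otherwise repeat from the last cut with signs reversed. We fix one such decomposition for each path.

### Forgetting short descents

Let $R\ge1$ be a constant. A descent with total displacement $\xi$ and duration $t$ is *short* if $\psi(\xi,t)\le R+\delta$ for all $2d-1$ functions $\psi$. Otherwise it is *long*. By (3.1),
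$$\sum_{\text{long descents}}(\text{weight})\,e^{\delta/4}\le40d\,e^{-R}.\tag{3.2}$$

The displacement of a short descent with $\lceil\delta\rceil=j$ lies in the box
$$\mathcal D_j=\{\xi\in\mathbb L:\ |u\cdot\xi|\le2(R+j)D,\ \ |u_i\cdot\xi|\le(R+j)\sqrt D\ \text{ for }i\ge2\}.$$
The *skeleton* of a path is its list of pieces, with each short descent replaced by the symbol $(j,\xi)$. We call this symbol a *jump*. Assign costs as follows.

| Piece | Cost |
|---|---|
| flat piece | weight |
| ascent | weight $\times\,e^{-\delta/4}$ |
| long descent | weight $\times\,e^{\delta/4}$ |
| jump $(j,\xi)$ | $r\,e^{-h-3(j-1)/4}$ |

The cost of a skeleton is the product of the costs of its pieces. By (2.2), the total cost of all jumps is
$$\sum_{j\ge1}|\mathcal D_j|\,re^{-h-3(j-1)/4}\le CR^d\,r\ell^dD^{(d+1)/2}e^{-h}\le CR^de^{-A}.\tag{3.3}$$
Choose $R$, and then $A$, so that the bounds (3.2) and (3.3) add up to at most $1/40$. Ascents have total cost at most $20$, and they alternate with descents. So the total cost of all skeletons is finite.

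### The union bound

Suppose that $z\ne0$ is occupied and $T(0,z)\le u\cdot z/2$. An optimal chain gives a path with steps $(x_{i+1}-x_i,\tau(x_i,x_{i+1}))$ and total gain $S\ge0$.

Its skeleton specifies a list of distinct sites ending at $z$. It requires these sites to be occupied, and it prescribes one hitting time for each retained step. These requirements involve distinct occupation variables and distinct walks. Their probability is therefore
$$r^{\#\text{jumps}}\prod_{\text{retained steps}}k(\xi,t).\tag{3.4}$$

By alternation, $\sum_{\rm ascents}\delta-\sum_{\rm descents}\delta\le S+3h$. Also, the cost of a jump is at least $re^{-(h+\delta)}e^{\delta/4}$, where $\delta$ is the excess of the descent it replaces. So the cost of the skeleton is at least (3.4) multiplied by $e^{S-(S+3h)/4}\ge e^{-h}$. Consequently
$$\sum_{z\neq0}\mathbf P\big(z\text{ is occupied},\ T(0,z)\le u\cdot z/2\big)\le e^h\sum_{\text{skeletons}}\text{cost}<\infty .$$

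The variable $T(0,z)$ is independent of the occupation of $z$. By Borel–Cantelli, almost surely $T(0,z)>u\cdot z/2$ for all but finitely many $z$. Taking $u=x/|x|$ and $z=nx$ gives $\mu(x)\ge|x|/2$ for $x\in\mathbb L\setminus\{0\}$. Homogeneity and continuity extend this to all $x$. ∎

## 4. A random path in a strip

For the rest of the paper,
$$W=W_*-A,\qquad\kappa=\pi^2/W^2,\qquad m=1+\kappa+A/D,\qquad\varepsilon=e^{-A}.$$
By (2.2),
$$e^W/(r\ell^d)\le C\varepsilon D^{(d+1)/2}.\tag{4.1}$$
We construct an auxiliary random path, independent of the frogs. Both probability and expectation for this path are written $Q$.

### 4.1 The height process

For $0<v<W$ let $F(v)=\frac W\pi\sin\frac{\pi v}W$. This function is $1$-Lipschitz, and
$$\tfrac2\pi\min(v,W-v)\le F(v)\le\min(v,W-v).$$
Let $V(t)$ be Brownian motion conditioned to stay in $(0,W)$ forever. Its law up to time $t$ has density
$$e^{\kappa t}\,\frac{F(V(t))}{F(V(0))}\,\mathbf 1\{V[0,t]\subset(0,W)\}\tag{4.2}$$
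with respect to Wiener measure. Its transition density is
$$q_t(v,v')=\frac2W\frac{F(v')}{F(v)}\sum_{j\ge1}e^{-(j^2-1)\kappa t}\sin\frac{j\pi v}W\sin\frac{j\pi v'}W .$$
Since $|\sin jx|\le j|\sin x|$,
$$q_t(v,v')\le CF(v')^2\,(D^{-1}+t^{-3/2}).\tag{4.3}$$
The same inequality shows that $q_t(v,v')\sim\frac2W\sin^2(\pi v'/W)$, uniformly in $v$ and $v'$, when $t/W^2\to\infty$.

For every starting height $v$,
$$Q\Big(\sup_{t\le3L}|V(t)-v|>W/20\Big)\le e^{-cL}.\tag{4.4}$$
Indeed, such a path passes through one of the points $v\pm W/40$, at distance at least $W/40$ from the boundary, and then moves by $W/40$. From such a point the density (4.2) is bounded, so the Gaussian tail bound applies.

Finally, use (4.2) for $t\le1$ and (4.3) for $t\ge1$. This gives
$$\int_0^Dq_t(v,v')\,dt\le C\big(F(v')+F(v')^2\big)\qquad\text{if }F(v)\ge1.\tag{4.5}$$

### 4.2 Steps and edges

Let $B$ be an independent Brownian motion in $u^\perp$, started at $0$. Put
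$$Y(t)=Y(0)+\big(2t+V(t)-V(0)\big)u+B(t).$$
Let $t_0=0$, and let $t_1<t_2<\cdots$ be an independent Poisson process of rate $1+\kappa$. The *states* $(Y_i,V_i)=(Y(t_i),V(t_i))$ form a Markov chain. Let $x_i=[Y_i]$ be the site nearest to $Y_i$.

A step $(\xi,t)=(Y_{i+1}-Y_i,\,t_{i+1}-t_i)$ has gain $\Delta=V_{i+1}-V_i$. By (4.2), its density from height $v$ is at most
$$(1+\kappa)\,e^{-t}g_t(\xi-2tu)\frac{F(v+\Delta)}{F(v)}=(1+\kappa)\,g_t(\xi)\,e^{\Delta}\frac{F(v+\Delta)}{F(v)},\tag{4.6}$$
where $F=0$ outside $(0,W)$. Call the step *regular* if
$$L^{-5}\le t\le5\log L,\qquad|\xi-2tu|^2\le40\,t\log L,\qquad|\xi|\ge L^{-5}.$$
A regular step has $|\xi|,|\Delta|\le C\log L$ and $|\xi|^2/4t\le30\log L$. In particular $g_t(\xi)\ge L^{-31}$.

Let $\eta=L^{-20}$. An *edge* is a triple $e=(x,y,J)$, where $x\ne y$ are sites and $J=(j\eta,(j+1)\eta]$ for some integer $j\ge0$. It is *open* if $x$ is occupied and $\tau(x,y)\in J$. This event depends only on the data at $x$, meaning its occupation variable and its walk. Put
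$$p(e)=r\,\mathbf P(\tau(x,y)\in J),\qquad\Delta(e)=u\cdot(y-x)-2\sup J .$$

A regular step from $Y_i$ to $Y_{i+1}$ *uses* the edge $e_i=(x_i,x_{i+1},J)$ for which $t_{i+1}-t_i\in J$. Its gain is within $3\eta$ of $\Delta(e_i)$. An edge is *regular* if some regular step can use it.

Over all $(\xi,t)$ compatible with a given regular edge, $g_t(\xi)$ varies by a factor $1+O(L^{-10})$. Lemma 1(a) therefore gives
$$p(e)=m\ell^{-d}\eta\,g_t(\xi)\,(1+O(L^{-10}))\ge L^{-52}\ell^{-d}.\tag{4.7}$$
Put $\vartheta=1-A/(2D)$. Comparing (4.6) with (4.7), we get, for every state and every regular edge $e$,
$$Q\Big[\frac{F(V_0)}{F(V_1)};\ \text{the first step uses }e\Big]\le\vartheta\,p(e)e^{\Delta(e)}.\tag{4.8}$$

Edges leaving the same site are dependent. For $e=(x,y,J)$ with $p(e)>0$, and $e'=(x,y',J')$ with $y'\ne y$, define
$$p(e'|e)=r\,\mathbf P\big(\tau(x,y')\in J'\ \big|\ \tau(x,y)\in J\big).$$
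Also define
$$w(s)=(1+|s|)e^s,\qquad\Xi(e)=\sum_{e'}p(e'|e)\,w(\Delta(e')),$$
where the sum is over all such $e'$.

**Lemma 3.** *From any state of height $v$,*
$$Q\big[\Xi(e_0)^{1/2};\ \text{the first step is regular}\big]\le C(1+1/F(v)).$$

*Proof.* Apply the Markov property of the walk at the earlier of the two hitting times. Summing over edges $e$ leaving a fixed site, we get
$$\sum_ep(e)e^{\Delta(e)/2}\,\Xi(e)\le C\sum k(\xi_1,t_1)k(\xi_2,t_2)\Big[e^{\Delta_1/2}w(\Delta_1+\Delta_2)+w(\Delta_1)e^{(\Delta_1+\Delta_2)/2}\Big],$$
where the right-hand sum is over pairs of steps, with gains $\Delta_1,\Delta_2$. This is bounded by (2.4), since $w(s)\le C(e^{3s/4}+e^{5s/4})$.

By (4.8) and the Lipschitz property of $F$, the quantity in the lemma is at most
$$C(1+1/F(v))\sum_ep(e)\,w(\Delta(e))\,\Xi(e)^{1/2}.$$
Now use $w\,\Xi^{1/2}\le e^{\Delta/2}\,\Xi+w^2e^{-\Delta/2}$, and (2.4) once more. ∎

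The next lemma bounds the chance that one path runs into another.

**Lemma 4.** *There is $K=K(d)\ge1$ such that the following hold, with*
$$\Gamma(s)=\Big(\frac D{\max(|s|,L^2)}\Big)^K .$$

*(a) Suppose that $x$ is a site, $|s|\le D$, and $|u\cdot(x-y)-2s|\le3L$. Then, starting from any state $(y,v)$,*
$$\frac{e^W}r\,Q\Big[\sum_{l:\,t_l\ge L^{-5}}e^{-V_l/2}\,\mathbf 1\{x_l=x\}\Big]\le C\varepsilon\,\Gamma(s).$$

*(b) If $e=(x,y,J)$ is regular and the site $y'$ is at distance at least $L^{-5}/2$ from both $x$ and $y$, then*
$$\frac{e^W}r\sum_{J':\ e'=(x,y',J')\text{ regular}}p(e'|e)\,w(\Delta(e'))\le\varepsilon L^K .$$

*Proof.* (a) If $Y(t)=y'$, then $V(t)$ equals $v_t:=v+u\cdot(y'-y)-2t$. The density of $Y(t)$ at $y'$ is at most $Cq_t(v,v_t)t^{-(d-1)/2}$. Integrate over the Poisson times and over the cell of $x$, which has volume $\ell^{-d}$. By (4.1) and (4.3), the left side in (a) is at most
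$$C\varepsilon D^{(d+1)/2}\sup_{[y']=x}\int_{L^{-5}}^\infty\mathbf 1\{0<v_t<W\}\,v_t^2e^{-v_t/2}\,(D^{-1}+t^{-3/2})\,t^{-(d-1)/2}\,dt .$$
Here $\int\mathbf 1\{v_t>0\}v_t^2e^{-v_t/2}\,dt\le C$. So the expression is always at most $\varepsilon L^C$, which handles $|s|\le L^2$.

Only times $t=s+O(L)$ contribute. If $s<-L^2$, the integral vanishes. If $s>L^2$, then $t\ge s/2$ and $t^{-3/2}\le C/D$, which gives the bound $C\varepsilon(D/s)^{(d-1)/2}$.

(b) By the Markov property and Lemma 1(a),
$$r^2\,\mathbf P\big(\tau(x,y)\le L,\ \tau(x,y')\le L\big)\le L^C\ell^{-2d}.$$
Divide by $p(e)$, and use (4.7), (4.1) and $w(\Delta(e'))\le L^C$. ∎

### 4.3 Good paths

For $z\in\mathbb R^d$ define a window and a tube:
$$I(z)=\{x\in\mathbb L:\ 0\le u\cdot(x-z)<1,\ \ |u_j\cdot(x-z)|\le\sqrt D\ \text{ for }j\ge2\},$$
$$U(z)=\{x\in\mathbb L:\ 1\le u\cdot(x-z)<D,\ \ |u_j\cdot(x-z)|\le3\sqrt D\ \text{ for }j\ge2\}.$$
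Let $\Sigma(z)$ be the set of states $(y,v)$ with $[y]\in I(z)$ and $W/3\le v\le2W/3$.

Fix $z$, and let $z'$ be one of the two points $z+Du\pm\sqrt D\,u_2$. Start the Markov chain in $\Sigma(z)$, and stop it at the first index $n$ with $u\cdot(x_n-z)\ge D$. Call the resulting path $\zeta$, and put
$$a_i=e^{-V_i/2},\qquad b_i=e^{-(W-V_i)/4}.$$
These measure proximity to the bottom and to the top of the strip.

Given constants $\delta_0$ and $M$, call $\zeta$ *good* if the following hold, with indices in $\{0,\dots,n\}$.

- **(G1)** $x_1,\dots,x_{n-1}\in U(z)$ and $(Y_n,V_n)\in\Sigma(z')$.
- **(G2)** $F(V_i)\ge\delta_0$ for all $i$.
- **(G3)** $D/4\le n\le D$, all steps are regular, and $|Y_i-Y_j|\ge L^{-5}$ for $i\ne j$.
- **(G4)** Each of the following is at most $M$:
$$\max_{j<n}b_j\Xi(e_j),\qquad\sum_jb_j,\qquad\sum_{i\ge1}\Gamma(t_i)a_i,\qquad\sum_{i\ne j}b_j\Gamma(t_i-t_j)a_i .$$

Note that (G1) implies $t_n=D/2+O(L)\le D$, and (G3) implies that the sites $x_i$ are distinct.

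**Lemma 5.** *There are $\delta_0,M,c_0>0$, depending only on $d$, such that $Q(\zeta\text{ is good})\ge c_0$ from every state in $\Sigma(z)$.*

*Proof.* We first show that (G1) has probability at least some $c_1>0$. Consider the following events in order.

1. We have $t_1\ge1$, and $2t+V(t)-V(0)\ge2$ for all $t\ge1$. The last inequality is automatic for $t\ge W$. By (4.2), and the corresponding fact for Brownian motion with drift, this event has probability at least $c$.

2. We have $V(D/2-W)\in[0.45W,0.55W]$. By the asymptotics of $q_t$, this has conditional probability at least $c$.

3. At the first time $\rho$ with $u\cdot(Y(\rho)-z)=D-1$, we have $V(\rho)\in[0.4W,0.6W]$. Since $|\rho-D/2|\le W$, this has conditional probability $1-o(1)$ by (4.4).

4. The first Poisson time after $\rho$ lies in $[\rho+1,\rho+2]$, and at that time $u\cdot(Y-z)\in[D+\frac14,D+\frac34]$. By (4.2), this has conditional probability at least $c$.

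Independently, by Brownian scaling, the following has probability at least $c$. Each transverse coordinate of $Y-z$ stays within $\frac52\sqrt D$ of zero during $[0,D]$, and each transverse coordinate of $Y-z'$ stays within $\frac12\sqrt D$ of zero during $[D/4,D]$. Together these events imply (G1).

It remains to show that, with probability at most $c_1/2$, (G1) holds and another condition fails. In the sums below we include all indices with $t_i\le D$.

*Condition (G2).* By (4.5), the expected number of indices with $F(V_i)<\delta_0$ is at most $C\delta_0^2$. Fix $\delta_0$ so that this is at most $c_1/8$.

*Condition (G3).* The bounds on $n$ follow from the law of large numbers for the Poisson process. From a height with $F\ge\delta_0$, the density (4.6) is at most $CLe^{-t}g_t(\xi-2tu)$. So one of the first two regularity conditions fails with probability $O(L^{-4})$ per step, and with probability $o(1)$ in $D$ steps. Using one transverse coordinate, the expected number of pairs with $|Y_i-Y_j|<L^{-5}$ is at most
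$$CD\int_0^DL^{-5}t^{-1/2}\,dt=o(1).$$

*Condition (G4).* By (4.5), for every fixed $s>0$,
$$Q\Big[\sum_i(a_i^s+b_i^s)\Big]\le C_s .\tag{4.9}$$
This controls $\sum_jb_j$. Together with Lemma 3, it also gives
$$Q\Big[\sum_j\big(b_j\Xi(e_j)\big)^{1/2}\,\mathbf 1\{F(V_j)\ge\delta_0,\ \text{the step from $Y_j$ is regular}\}\Big]\le C,$$
which controls the maximum.

For the last two sums we use the fractional moment $s=1/(10K)$. Then $\Gamma^s\le L^{1/10}$. By (4.3), from any starting height,
$$Q\Big[\sum_{L\le t_i\le D}\Gamma(t_i)^s(a_i^s+b_i^s)\Big]\le C\int_L^D\Gamma(t)^s(D^{-1}+t^{-3/2})\,dt\le C .\tag{4.10}$$
We claim that
$$Q\Big[\sum_{i\ge1}\big(\Gamma(t_i)a_i\big)^s+\sum_{i\ne j}\big(b_j\Gamma(t_i-t_j)a_i\big)^s\Big]\le C .$$
Terms with time gap at least $L$ are covered by (4.10). For the double sum, apply it at the earlier index and then use (4.9).

For smaller time gaps, (4.4) shows that the two heights differ by at most $W/20$, except with probability $e^{-cL}$. If they do, then $a_i\le e^{-cL}$ in the first sum, because $V_0\ge W/3$, and $b_ja_i\le e^{-cL}$ in the second. These terms therefore contribute at most $L^Ce^{-cL}$. This proves the claim.

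Since $(\sum y_i)^s\le\sum y_i^s$ for $y_i\ge0$, Markov's inequality finishes the proof once $M$ is large. ∎

## 5. The second moment

Put $\Lambda=e^W/(rW)$. For a finite measure $\nu$ on states, define
$$\widehat\nu(x)=\int\mathbf 1\{[y]=x\}\,e^{-v/2}\,\nu(dy,dv),\qquad\mathcal E(\nu)=\Lambda\sum_x\widehat\nu(x)^2 .$$
We call $\mathcal E(\nu)$ the *energy* of $\nu$.

Let $z,z'$ be as above, with $0\notin I(z)\cup U(z)$. Let $\nu$ be a probability measure on $\Sigma(z)$, and let $Q_\nu$ be the law of $\zeta$ started from $\nu$. Define
$$\chi(\zeta)=\prod_{i<n}\frac{\mathbf 1\{e_i\text{ is open}\}}{p(e_i)},\qquad\nu'(\cdot)=Q_\nu\big[\chi(\zeta);\ \zeta\text{ good},\ (Y_n,V_n)\in\cdot\,\big].$$
This is a random measure on $\Sigma(z')$. It depends only on the data in $I(z)\cup U(z)$. Write $|\nu'|$ for its mass.

**Lemma 6.** *Let $A$ be large, and suppose that $\mathcal E(\nu)\le e^{-A/16}$. With probability at least $1-Ce^{-A/16}$,*
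$$|\nu'|>0\qquad\text{and}\qquad\mathcal E(\nu'/|\nu'|)\le e^{-A/16}.$$

*Proof.* A good path has distinct sites, so $\mathbf E\chi(\zeta)=1$. By Lemma 5, $\mathbf E|\nu'|\ge c_0$. We will show that
$$\operatorname{Var}|\nu'|\le C(\mathcal E(\nu)+\varepsilon),\qquad\mathbf E\,\mathcal E(\nu')\le C(e^{-A/8}\mathcal E(\nu)+\varepsilon).\tag{5.1}$$
Given (5.1), the inequalities of Chebyshev and Markov give $|\nu'|\ge c_0/2$ and $\mathcal E(\nu')\le(c_0/2)^2e^{-A/16}$, outside an event of probability $Ce^{-A/16}$. This proves the lemma.

Let $\mathcal K(\zeta,\zeta')=\mathbf E[\chi(\zeta)\chi(\zeta')]$. This equals $1$ if the two paths share no site. Fix a good path $\zeta$, and average over a second path $\zeta'$ to define
$$Z_1=Q_\nu\big[\mathcal K;\ \zeta'\text{ good},\ \zeta'\text{ shares a site with }\zeta,\ x'_{n'}\ne x_n\big],$$
$$Z_2=Q_\nu\big[\mathcal K\,\Lambda a_ne^{-V'_{n'}/2};\ \zeta'\text{ good},\ x'_{n'}=x_n\big].$$
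The extra factor in $Z_2$ is at least $1$, since both terminal heights are at most $2W/3$. Hence
$$\operatorname{Var}|\nu'|\le Q_\nu[Z_1+Z_2;\ \zeta\text{ good}],\qquad\mathbf E\,\mathcal E(\nu')=Q_\nu[Z_2;\ \zeta\text{ good}].$$
Put $\mathcal E_\zeta=\Lambda a_0\widehat\nu(x_0)$, so that $Q_\nu[\mathcal E_\zeta]=\mathcal E(\nu)$. It suffices to prove
$$Z_1\le C(\mathcal E_\zeta+\varepsilon),\qquad Z_2\le C(e^{-A/8}\mathcal E_\zeta+\varepsilon).\tag{5.2}$$

**Step 1: runs.** A *run* $[i,j]$, with $i\le j$, is a maximal string of consecutive sites of $\zeta'$ of the form $x_i,x_{i+1},\dots,x_j$. Runs may occur in any order along $\zeta$. The sets $I(z),U(z),I(z')$ are disjoint. So the initial site of one path can coincide only with the initial site of the other, and likewise for terminal sites.

If $\mathcal K>0$, the two paths use the same edges within each run. If $j<n$, then $\zeta'$ leaves $x_j$ by a regular edge $e'$ that does not end at $x_{j+1}$. The data at different sites are independent, so $\mathcal K$ is a product over runs. The factor of the run $[i,j]$ is
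$$\frac{p(e'|e_j)}{r\,p(e')}\prod_{l=i}^{j-1}\frac1{p(e_l)}\quad\text{if }j<n,\qquad\qquad\prod_{l=i}^{n-1}\frac1{p(e_l)}\quad\text{if }j=n.\tag{5.3}$$

We sum over the list of runs and over the indices of $\zeta'$ at which they begin, using the Markov property. From now on, the only goodness conditions we keep for $\zeta'$ are (G2) and regularity of its steps.

**Step 2: one run.** Suppose that $\zeta'$ is at site $x_i$ with height $v$. Define the *entrance factor*
$$\alpha_i(v)=\frac{e^W}r\,a_i\,\frac{e^{-v/2}}{F(v)} .$$
If $\zeta'$ follows the edges of $\zeta$ up to $x_j$, its height there is $\tilde v+O(D\eta)$, where $\tilde v=v+V_j-V_i$. We may therefore assume $\tilde v\le W+1$.

First let $j<n$. After $\zeta'$ leaves by $e'$, the value of $F$ at its height is at most $W+1-\tilde v+|\Delta(e')|$. Iterate (4.8), noting that the ratios of $F$ telescope. The probability of following the run and leaving by $e'$, multiplied by (5.3), is then at most
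$$\frac Cr\,e^{V_j-V_i}\,p(e'|e_j)\,e^{\Delta(e')}\,\frac{W+1-\tilde v+|\Delta(e')|}{F(v)} .$$
We have the identity
$$e^{V_j-V_i}=e^W\,a_i\,b_j^2\,e^{-v/2}\,e^{-(W-\tilde v)/2}.$$
So the preceding bound is at most
$$C\,\alpha_i(v)\cdot b_j^2\,p(e'|e_j)\,w(\Delta(e')).\tag{5.4}$$
Call $b_j^2\,p(e'|e_j)\,w(\Delta(e'))$ the *exit factor*.

Now let $j=n$, and include the extra factor in $Z_2$. The same argument, with $F\le W$, gives the bound
$$C\vartheta^{n-i}e^{V_n-V_i}\frac W{F(v)}\,\Lambda a_ne^{-\tilde v/2}=C\,\alpha_i(v)\,\vartheta^{n-i}.\tag{5.5}$$

**Step 3: reaching the first run.** If the first run starts at $x_0$, then $F(v)\ge cW$. The entrance factor, integrated over initial states of $\zeta'$ at the site $x_0$, is at most $C\mathcal E_\zeta$.

For $i\ge1$, (G2) gives $\alpha_i(v)\le C(e^W/r)a_ie^{-v/2}$. Apply Lemma 4(a) with $s=t_i$. The total contribution of reaching a first run at some $i\ge1$, including its entrance factor, is at most
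$$C\varepsilon\sum_{i\ge1}\Gamma(t_i)a_i\le C\varepsilon$$
by (G4).

**Step 4: between two runs.** Suppose that one run ends at $x_j$ and the next begins at $x_i$, where $i\ne j$. We bound the contribution of the exit factor, the intervening steps, and the next entrance factor.

Suppose first that $e'$ does not end at $x_i$. Apply Lemma 4(a), with $s=t_i-t_j$, from the state reached after $e'$. This is allowed because that state is within $C\log L$ of $Y_j$, and
$$|u\cdot(Y_i-Y_j)-2(t_i-t_j)|\le W.$$
Summing over $e'$ gives at most $C\varepsilon\,b_j^2\,\Xi(e_j)\,\Gamma(t_i-t_j)\,a_i$.

Suppose instead that $e'$ ends at $x_i$. Then $i\ne j+1$ and $|x_i-x_j|\le C\log L$. So $|t_i-t_j|\le L$ and $\Gamma(t_i-t_j)=L^K$. By (G3), Lemma 4(b) applies, and it gives at most $C\varepsilon\,b_j^2\,\Gamma(t_i-t_j)\,a_i$.

By (G4), the sum of both contributions over all $i,j$ is at most
$$C\varepsilon\sum_{i\ne j}b_j\Gamma(t_i-t_j)a_i\le C\varepsilon .$$

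**Step 5: summation.** If the last run ends at $j<n$, its exit factors sum to at most $\sum_{j<n}b_j^2\Xi(e_j)\le M^2$. The remaining steps contribute at most $1$. If the last run ends at $n$, use (5.5) with $\vartheta\le1$.

The bound (5.4) is a product of a function of the entrance and a function of the exit. We can therefore drop the constraint $i\le j$ within each run, and the sums over indices separate. Paths $\zeta'$ with exactly $q$ runs contribute at most
$$C(\mathcal E_\zeta+\varepsilon)(C\varepsilon)^{q-1}$$
to either $Z_1$ or $Z_2$. For large $A$ this is summable over $q\ge1$, and we get the first bound in (5.2).

In $Z_2$, the only term without a factor $\varepsilon$ comes from the single run $[0,n]$. By (5.5) and (G3), it is at most $C\vartheta^n\mathcal E_\zeta\le Ce^{-A/8}\mathcal E_\zeta$. This proves the second bound in (5.2). ∎

## 6. Proof of Proposition B

### Passage time across one block

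For a state $(y,v)$ put $\mathsf t(y,v)=(u\cdot y-v)/2$. Along the auxiliary path,
$$\mathsf t(Y_n,V_n)-\mathsf t(Y_0,V_0)=t_n.$$
If the path is good and all its edges are open, then $T(x_0,x_n)\le t_n+n\eta\le t_n+1$.

Suppose that, for some number $\Theta$,
$$T(0,[y])\le\mathsf t(y,v)+\Theta\qquad\text{for $\nu$-almost every }(y,v).\tag{6.1}$$
By the triangle inequality for $T$, (6.1) then holds for $\nu'$ with $\Theta+1$ in place of $\Theta$.

### Oriented percolation

For integers $i\ge0$ and $j$ with $i+j$ even, put
$$z_{i,j}=(i+1)Du+j\sqrt D\,u_2 .$$
Row by row, we give some of the vertices $(i,j)$ a probability measure on $\Sigma(z_{i,j})$ of energy at most $e^{-A/16}$.

The vertex $(0,0)$ receives the uniform measure on $I(z_{0,0})\times\{W/2\}$. Its energy is
$$\Lambda e^{-W/2}/|I(z_{0,0})|\le Ce^{W/2}/N=o(1).$$

A vertex $(i,j)$ that has a measure is declared *open* if the conclusion of Lemma 6 holds for both targets $z_{i+1,j\pm1}$. In that case it passes the two normalized measures to the vertices $(i+1,j\pm1)$. A vertex that is offered two measures keeps the one from the smaller $j$. Vertices without a measure are declared open and pass nothing on.

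Given the earlier rows, the outcome in row $i$ depends only on the data in the slab $(i+1)D\le u\cdot x<(i+2)D$, which have not been used before. Each vertex is conditionally open with probability at least $1-Ce^{-A/16}$. Sets of vertices whose $j$-coordinates differ by more than $6$ use disjoint data.

By [10], a Bernoulli family on $\mathbb Z$ with fixed range of dependence dominates an independent family of any prescribed density below $1$, provided its marginals are close enough to $1$. Apply this conditionally in each row, with $A$ a sufficiently large constant. The open vertices then dominate supercritical oriented site percolation [7]. So, with positive probability, there is an infinite open oriented path from $(0,0)$. By induction, every vertex on this path has a measure.

### Conclusion

By the shape theorem, the initial measure satisfies (6.1) with an almost surely finite random $\Theta$. On the percolation event we therefore obtain sites $y_i$ such that
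$$u\cdot y_i\ge iD,\qquad T(0,y_i)\le\tfrac12\,u\cdot y_i+i+\Theta+1\le\big(\tfrac12+\tfrac1D\big)\,u\cdot y_i+\Theta+1 .$$
The limit shape is deterministic, so the shape theorem gives
$$\max\{u\cdot x:\ \mu(x)\le1\}\ge\big(\tfrac12+\tfrac1D\big)^{-1}.$$

This holds for every unit vector $u$, with the same $m$ and the same threshold for $r$. The compact convex set $\{\mu\le1\}$ therefore contains the Euclidean ball of radius $(\frac12+\frac1D)^{-1}$. Finally,
$$m=1+\frac{\pi^2}{(W_*-A)^2}+\frac AD=1+\frac{\pi^2}{W_*^2}+O(L^{-3}).$$
This proves Proposition B, and with it the Theorem. ∎
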